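\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\id}{id}

\title{Oriented boundaries and the labeling of partial $k$-trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how small a graph can be if it contains every $n$-vertex graph of treewidth at most $k$ as an induced subgraph.
By cutting such graphs into pieces with ordered boundaries, and retaining only approximate counts of the pieces of each type, we show that $k^{O(k)}n$ vertices suffice.
We also show that $k^{(1-o(1))k}n$ vertices are necessary once $n\ge 2^{4k+1}$.
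Optimal adjacency labels therefore have $\log n+\Theta(k\log k)$ bits.
This settles a question of Gavoille and Labourel: labels of $\log n+O(1)$ bits exist for every fixed $k$, but the additive term cannot be linear in $k$.
\end{abstract}

\section{Introduction}
\subsection{Partial $k$-trees and universal graphs}
The problem of describing a graph by short labels on its vertices has a long history in the case of trees.
The natural next case is that of their higher-dimensional analogues.

\begin{definition}
A \emph{$k$-tree} is a graph built from $K_{k+1}$ by repeatedly choosing a $k$-clique and joining a new vertex to it.
A \emph{partial $k$-tree} is a subgraph of a $k$-tree, or equivalently a graph of treewidth at most $k$.
\end{definition}

\begin{definition}
An \emph{embedding} of $G$ in $U$ is an isomorphism of $G$ onto an induced subgraph of $U$.
We write $u_k(n)$ for the least number of vertices of a graph in which every partial $k$-tree with at most $n$ vertices embeds.
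\end{definition}

As Kannan, Naor and Rudich \cite{knr} observed, this is a question about labels.
Exactly $\lceil\log u_k(n)\rceil$ bits are needed to give the vertices of each such graph distinct labels so that adjacency can be read from two labels alone.
(Logarithms are to base $2$.)

For forests, Chung \cite{chung} proved $u_1(n)=O(n\log n)$, Alstrup and Rauhe \cite{ar} obtained labels of $\log n+O(\log^*n)$ bits, and Alstrup, Dahlgaard and Knudsen \cite{adk} reached the optimal $\log n+O(1)$.
For general $k$, Gavoille and Labourel \cite{gl} gave labels of $\log n+O(k\log\log(n/k))$ bits in 2007.
They asked whether $\log n+O(k)$ bits suffice, which would match the bound obtained by counting the graphs.
The best result so far for fixed $k$ is that of Rotbart \cite{rotbart}, who achieves $\log n+O(\log\log^*n)$ bits.
He records that a constant additive term is unknown for every $k\ge2$, and he also asks for a polynomial dependence on $k$.

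We determine the order of the additive term:
\begin{equation}\label{eq:main}
 k\log k-O(k\log\log k)\;\le\;\log\frac{u_k(n)}{n}\;\le\;O(k\log k).
\end{equation}
The upper bound holds for all $k\ge2$ and all $n$, and is proved in Theorem~\ref{thm:upper} by iterating the construction of Proposition~\ref{prop:assembly}.
The lower bound holds for all large $k$ and all $n\ge2^{4k+1}$, and is proved in Theorem~\ref{thm:lower}.
Our results concern the length of the labels only; we make no claim that they can be decoded quickly.

\subsection{Method and conventions}
Our method has a parallel in Gainer-Dewar's enumeration of unlabeled $k$-trees \cite{gd}.
The symmetries of the cliques in a $k$-tree obstruct a recursive description.
He breaks them by orienting the cliques, keeps track of how the orientation of a parent is translated to its children, and then passes to a quotient.
Our treatment of large pieces of a partial $k$-tree is similar.
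The boundary of each piece is ordered, and the type of a piece includes the map translating its boundary order to that of its parent.
We then forget how the pieces are arranged and keep only the approximate number of each type.
This quotient is small enough to be written into the labels of the few vertices that need it.

Several ingredients have earlier sources.
Lemma~\ref{lem:id} is a form of the method of \cite{gl}.
Sorting subtrees into size classes, and storing rough counts of the classes at the parent, is a feature of \cite{adk}.
Rotbart \cite{rotbart} also assigns intervals to vertices and uses auxiliary `slot graphs' obtained by counting; our Lemma~\ref{lem:pack} is a device of this kind.
The lower bound, like that of Hatami and Hatami \cite{hh}, plays a random choice of graphs against a small number of possible decoders.

Throughout, $k\ge2$, all implied constants are absolute, and $[B]=\{1,\dots,B\}$.
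We write $|U|$ for the number of vertices of a graph $U$, and $\partial Q$ for the set of vertices outside $Q$ that have a neighbor in $Q$.
In a rooted tree decomposition, the \emph{top} of a vertex is the highest node whose bag contains it.

We say that an object is \emph{determined by $x$ and $a$ bits of advice} if it is the value of a fixed function at $x$ and a suitable string of $a$ bits.
This function may depend on the numerical parameters of the statement, but not on the graph or the other data.
On arguments that never occur it is defined arbitrarily.

\section{A separation lemma for partial $k$-trees}
We will cut a partial $k$-tree into pieces of at most $s$ vertices and reserve the same number of labels for each piece.
Since this will be done on an unboundedly large number of scales, we cannot afford to lose a constant factor each time.
We therefore need pieces that are nearly full on average.

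\begin{lemma}\label{lem:sep}
Let $1/\eps\ge2$ be an integer, let $B=16(k+1)/\eps^2$, and let $s,n$ be positive integers with $n\ge4Bs$.
Let $G$ be a partial $k$-tree, and let $P\subseteq V(G)$ satisfy $|P|\le n$ and $|V(G)\setminus P|\le4B$.
Then $P$ can be partitioned into a \emph{skeleton} $X$ and at most $(1+4\eps)n/s$ \emph{pieces} so that:
\begin{enumerate}
\item[(i)] $|X|\le Bn/s$;
\item[(ii)] every piece $Q$ has $|Q|\le s$ and $|\partial Q|\le B$, and $\partial Q$ meets no other piece;
\item[(iii)] the graph $\Gamma$ obtained from $G[X]$ by making each set $\partial Q\cap X$ a clique has treewidth less than $5B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a rooted tree decomposition $T$ of $G$ in which bags have at most $k+1$ vertices and nodes have at most two children.
The weight of a node is the number of vertices of $P$ whose top it is.
For as long as possible, select a deepest node whose remaining subtree has weight greater than $\eps s$, and set that subtree aside.
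Select also the top of every vertex outside $P$.
At most $n/(\eps s)+4B\le3n/(2\eps s)$ nodes are selected.

Let $Z$ be the closure of the selected set under least common ancestors, a standard step (see \cite{flms}) which at most doubles its size.
The forest $T-Z$ has at most $2|Z|+1\le7n/(\eps s)$ components.
Each has weight at most $\eps s$ and is adjacent to at most two nodes of $Z$, one above it and one below.

Let $X$ consist of the vertices of $P$ in the bags of $Z$.
Then $|X|\le3(k+1)n/(\eps s)$, which gives (i).
Every other vertex of $P$ has all its bags in one component of $T-Z$, and we call the set of such vertices the \emph{part} of that component.
A part has at most $\eps s$ vertices.
Any neighbor outside the part occurs both in a bag of the component and in a bag of $Z$, so it lies in one of the at most two adjacent bags of $Z$.

Contract each component to a single node, obtaining a tree $T^*$ of maximum degree at most three.
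Fix a closed walk that traverses each edge of $T^*$ twice; it visits each node at most four times.
List the components in order of first visit, and divide the list into consecutive groups.
A group is closed as soon as its parts contain more than $(1-\eps)s$ vertices or it has $8/\eps^2$ members.
The union of the parts in a group, if nonempty, is a piece.
This gives (ii), and the number of pieces is at most
\[
 \frac{n}{(1-\eps)s}+\frac{\eps n}{s}+1\le(1+4\eps)\frac ns.
\]

For (iii), give each node of $Z$ its old bag and each contracted node the union of the adjacent bags, intersected with $X$ in both cases.
This is a tree decomposition of $G[X]$ with bags of size at most $2(k+1)\le B$.
Each piece $Q$ corresponds to a stretch of the walk, from the first visit to its first component to the first visit to its last.
Add $\partial Q\cap X$ to every bag on this stretch.
Each added vertex already occurs on the stretch, so the result is a tree decomposition of $\Gamma$.
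Different stretches occupy disjoint time intervals, so each bag gains at most $4B$ vertices.
\end{proof}

Skeleton vertices are about $s$ times rarer than the others, so their labels can carry nearly $\log s$ extra bits.
They must use these bits to recognize the pieces attached to them.

\section{Oriented cliques}
\subsection{Breaking symmetry}
We orient all the cliques of $\Gamma$ at once by ordering its vertices.
We use Bodlaender's theorem \cite{bod} that a graph with at most $m$ vertices and treewidth less than $w$ has a rooted tree decomposition of depth $O(\log m)$ with bags of size at most $3w$.

\begin{lemma}\label{lem:id}
Let $w\ge2$ and $m\ge4$.
There is a set of $O(mw\log m)$ \emph{identifiers} with the following property.
The vertices of any graph $\Gamma$ with at most $m$ vertices and treewidth less than $w$ can be linearly ordered and given distinct identifiers so that each vertex $x$ has fewer than $3w$ earlier neighbors.
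The identifier of each earlier neighbor is determined by $\id(x)$ and $O(\log(w\log m))$ bits of advice.
\end{lemma}

\begin{proof}
Take Bodlaender's decomposition, and number the vertices $1,2,\dots$ according to the preorder of their tops.
If $y$ is an earlier neighbor of $x$, then the top of $y$ is equal to or an ancestor of the top of $x$, and $y$ lies in the bag at the top of $x$.
Hence there are fewer than $3w$ such $y$.

Let $I(y)$ be the set of vertices $x\ge y$ whose tops lie in the subtree at the top of $y$.
This is an interval of integers.
If $y<x$, then either $I(x)\subsetneq I(y)$ or the two intervals are disjoint, and the first case holds when $x$ and $y$ are adjacent.
Let $d(y)=O(w\log m)$ be the number of these intervals that contain $y$.
Following \cite{sv}, let $2^{h(y)}$ be the largest power of $2$ that divides an element of $I(y)$.
Only one element $\mu(y)$ of $I(y)$ is a multiple of $2^{h(y)}$.

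Put $\id(y)=(d(y),\mu(y))$.
Distinct vertices with the same value of $d$ have disjoint intervals, so the identifiers are distinct.
If $y$ is an earlier neighbor of $x$, then $\mu(x)\in I(y)$, so $\mu(y)$ is obtained by rounding $\mu(x)$ up or down to a multiple of $2^{h(y)}$.
The advice consists of $d(y)$, $h(y)$, and the direction of rounding.
\end{proof}

Label each vertex of a partial $k$-tree by its identifier and the advice for its earlier neighbors, and declare two labels adjacent when one names the identifier of the other.
This recovers the following form of the bound in \cite{gl}.

\begin{corollary}\label{cor:gl}
For $n\ge4$ we have $u_k(n)\le n(k\log n)^{O(k)}$.
\end{corollary}

\subsection{Packing intervals}
Next we need to pack intervals tightly in such a way that each can be found from its name.
The proof uses the matching argument familiar from hashing with several choices \cite{fpss}.

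\begin{lemma}\label{lem:pack}
Let $R\ge4$ and $0<\eps\le1$.
Suppose that some items have distinct keys in $[R]$ and positive integer lengths with sum $\ell\le R$.
Then the items can be given disjoint half-open intervals with integer endpoints in $[0,(1+\eps)\ell]$, each at least as long as its item.
The interval of an item is determined by its key and $O(\log(\eps^{-1}\log R))$ bits of advice.
\end{lemma}

\begin{proof}
For $0<\delta\le1$, call $0$ and the numbers $\lfloor(1+\delta)^j\rfloor$, $j\ge0$, \emph{$\delta$-round}.
Rounding a nonnegative integer up to a $\delta$-round number multiplies it by at most $1+\delta$, and there are $O(\delta^{-1}\log R)$ such numbers up to $2R$.
Put $\eta=\eps/8$ and $d=\lceil c\eta^{-1}\log R\rceil$, where $c$ is a large constant.

For $1\le t\le2R$, let $r=\lfloor(1+\eta)t\rfloor$.
We claim that each key can be given a list of $d$ cells in $[r]$ so that the lists of any $t$ or fewer keys have distinct representatives.
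If $t\le2/\eta$, every list can contain all the cells.
Otherwise $r\ge(1+\eta/2)t$, and we choose all entries independently and uniformly.
The probability that Hall's condition fails for some set of at most $t$ keys is at most
\[
 \sum_{j=1}^{t}R^jr^j(t/r)^{dj}\le\sum_{j\ge1}\bigl(3R^2(1+\eta/2)^{-d}\bigr)^j<1.
\]
This proves the claim, and we fix such lists for every $t$.

Round the length of each item up to an $\eta$-round number.
This sorts the items into at most $\Lambda=O(\eta^{-1}\log R)$ classes.
For each class, round the number of its items up to an $\eta$-round number $t$, and make a row of $\lfloor(1+\eta)t\rfloor$ cells of the rounded length.
Place the items of the class in distinct cells taken from their lists.
Lay the rows out one after another, starting each at the first available $(\eta/\Lambda)$-round number.
The last row ends no later than
\[
 (1+\eta/\Lambda)^\Lambda(1+\eta)^3\ell\le e^{\eps/2}\ell\le(1+\eps)\ell.
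\]
The advice for an item gives its rounded length, the number $t$, the start of its row, and the entry of its list that was used.
Each of these has $(\eps^{-1}\log R)^{O(1)}$ possible values.
\end{proof}

\subsection{Encoding cliques by slots}
An oriented clique can be read as a word, and so as a path in a directed graph.
Nesting the intervals of Lemma~\ref{lem:pack} along these paths assigns each clique a number that all its vertices can recognize.
The \emph{rank} of $x$ in a clique is $j$ if $x$ is its $j$th vertex, and is $0$ if $x$ does not belong to it.

\begin{theorem}\label{thm:slots}
Let $\Gamma$, with its order and identifiers, be as in Lemma~\ref{lem:id}, and let $0<\eps\le1$.
Let $C_1,\dots,C_t$ be cliques of $\Gamma$, possibly empty or repeated, where $t\le m$.
Then there are distinct \emph{slots} $\sigma_1,\dots,\sigma_t\in\{0,\dots,\lfloor\theta t\rfloor-1\}$, and for each vertex $x$ a function $\rho_x$ on the nonnegative integers, such that $\rho_x(\sigma_i)$ is the rank of $x$ in $C_i$ for every $i$.
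The function $\rho_x$ is determined by $\id(x)$ and $a$ bits of advice.
Here we may take either
\begin{enumerate}
\item[(a)] $\theta=1+\eps$ and $a=2^{O(w)}\log(\eps^{-1}\log m)$, or
\item[(b)] $\theta=2(3w)^w$ and $a=w^{O(1)}\log\log m$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $t\ge1$, and in case (b) we take $\eps=1$.
We form an acyclic directed graph $D$, whose vertices we call states, as a union of $t$ paths from a common source.
For $C_i=\{y_1<\dots<y_j\}$ the path has $j\le w$ arcs, and its $h$th state after the source is
\[
 (y_1,\dots,y_h)\ \text{ in case (a)},\qquad (y_h,\,j-h)\ \text{ in case (b)}.
\]
We say that this state \emph{carries} $y_h$.
Its key is $\id(y_h)$ in case (a) and $(\id(y_h),j-h)$ in case (b), so the out-neighbors of any state have distinct keys.

Every directed walk in $D$ has at most $w$ arcs, and the vertices carried along it increase.
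The number of walks from the source to a given state is at most $W$, where $W=1$ in case (a) and $W=(3w)^w$ in case (b).
Indeed, an arc into $(y,h)$ comes from the source or from $(y',h+1)$ with $y'$ an earlier neighbor of $y$.

Let $\eta=\eps/(2w+2)$, and let $n(q)$ be the number of the $t$ paths that end at $q$.
We define the \emph{size} of each state, working back toward the source.
At $q$, form one item for each out-neighbor, with the key and size of that out-neighbor.
If $n(q)>0$, add a \emph{terminal} item of length $n(q)$ with a reserved key.
Pack these items by Lemma~\ref{lem:pack} with precision $\eta$, and let the size of $q$ be the largest endpoint used.
By induction,
\[
 \operatorname{size}(q)\le(1+\eta)^{w+1}\sum_{q'}\#\{\text{walks from $q$ to $q'$}\}\,n(q')\le(1+\eps)Wt=\theta t,
\]
and the same bound holds for the total length of the items at $q$.
So one value $R=(mw^w)^{O(1)}$ serves for every packing, and each arc needs $O(\log(\eps^{-1}w\log m))$ bits of advice.

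Each walk from the source now receives an interval.
The empty walk receives $[0,\operatorname{size}(\text{source}))$.
If a walk ending at $q$ has an interval starting at $o$, then its extension by an arc $qq'$ receives the interval of the item $q'$ in the packing at $q$, translated by $o$.
We translate the terminal item of $q$ in the same way.

Number the paths ending at $q$ from $0$ to $n(q)-1$.
Let $\sigma_i$ be the correspondingly numbered position in the translated terminal item of the path of $C_i$.
The items in each packing are disjoint, and the packing at $q'$ fits inside any interval given to $q'$.
It follows that the slots are distinct, and that $\sigma_i$ lies in the interval of a walk if and only if that walk is an initial segment of the path of $C_i$.

Let $K_x$ consist of $x$ and its earlier neighbors.
Let $D_x$ be the subgraph of $D$ induced by the source and the states that mention only vertices of $K_x$.
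There are at most $2^{3w}$ possible arcs in $D_x$ in case (a), and $O(w^3)$ in case (b).
The advice for $x$ gives the identifiers of $K_x$, says which of these arcs are present, and gives the packing advice for each one.
This has the stated length and determines the interval of every walk from the source in $D_x$.

Define $\rho_x(\sigma)$ to be the length of the walk in $D_x$, from the source to a state carrying $x$, whose interval contains $\sigma$; put $\rho_x(\sigma)=0$ if there is none.
There is at most one such walk, since no walk carries $x$ twice.
If $x\in C_i$, then the part of the path of $C_i$ leading to $x$ lies in $D_x$, because $C_i$ is a clique.
Hence $\rho_x(\sigma_i)$ is the rank of $x$ in $C_i$.
\end{proof}

Part (a) wastes almost no slots, while part (b) needs little advice when $w$ is large.
We will use (b) once and (a) repeatedly.

\section{Partial $k$-trees with boundary}
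\subsection{Hosts and patterns}
Theorem~\ref{thm:slots} tells a skeleton vertex which pieces it touches, but not which vertices of those pieces are its neighbors.
To pass on this information we strengthen the notion of a universal graph.

\begin{definition}
An \emph{$(s,B)$-host} is a graph $U$ with a set $\F$ of maps from $V(U)$ to subsets of $[B]$, called \emph{patterns}, that has the following property.
Let $G$ be any partial $k$-tree whose vertices are divided into a set $P$ with $|P|\le s$ and an ordered \emph{boundary} $z_1,z_2,\dots$ of at most $B$ vertices.
Then there are an embedding $\varphi$ of $G[P]$ in $U$ and a pattern $f\in\F$ such that
\[
 f(\varphi(v))=\{j: vz_j\in E(G)\}\qquad\text{for every }v\in P.
\]
\end{definition}

Any $(s,B)$-host has at least $u_k(s)$ vertices.
In the other direction, we have a simple construction.

\begin{lemma}\label{lem:tag}
There is an $(s,B)$-host with $2^Bu_k(s)$ vertices and one pattern.
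\end{lemma}

\begin{proof}
Replace each vertex of a universal graph by $2^B$ copies indexed by the subsets of $[B]$, two copies being adjacent when their originals are.
The pattern sends each copy to its index.
\end{proof}

We cannot pay this factor of $2^B$ on every scale.
Instead we will let the number of patterns grow.

\subsection{Patterns as quotients}
We build a large host from copies of a small one.
If pieces of the same type are placed in consecutive copies, the pattern on the large host depends only on how much room each type receives.

\begin{proposition}\label{prop:assembly}
Let $\eps,B,s,n$ be as in Lemma~\ref{lem:sep}, let $0\le B'\le4B$, and let $(U,\F)$ be an $(s,B)$-host.
Put $m=\lfloor Bn/s\rfloor$, $w=5B$ and $M=|\F|(B'+1)^B$, and let $(\theta,a)$ be either of the pairs in Theorem~\ref{thm:slots}.
Then there is an $(n,B')$-host $(U',\F')$ with
\begin{equation}\label{eq:assembly}
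 |U'|\le\theta(1+5\eps)\frac ns|U|+\frac ns\,2^E,\qquad |\F'|\le(5\theta M/\eps)^M,
\end{equation}
where
\begin{equation}\label{eq:E}
 E=Ma+M\log(5\theta M/\eps)+O\bigl(B\log(B\log m)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
We first describe the data attached to a single graph.
Let $G$ consist of a set $P$ of at most $n$ vertices and a boundary $z_1,z_2,\dots$ of at most $B'$ vertices.
Apply Lemma~\ref{lem:sep}, and order the resulting graph $\Gamma$ by Lemma~\ref{lem:id}.

For each piece $Q$, order $\partial Q$ by listing first $\partial Q\cap X$ in the order of $\Gamma$, and then the vertices $z_j$ that it contains.
Applying the host property to $G[Q\cup\partial Q]$ gives an embedding $\varphi_Q$ of $G[Q]$ in $U$ and a pattern $f_Q$.
Define $\pi_Q\colon[B]\to\{0,\dots,B'\}$ by setting $\pi_Q(i)=j$ if the $i$th vertex of $\partial Q$ is $z_j$, and $\pi_Q(i)=0$ otherwise.
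The \emph{type} of $Q$ is $(f_Q,\pi_Q)$, so there are $M$ possible types.

For each type $\tau$ separately, apply Theorem~\ref{thm:slots} to the cliques $\partial Q\cap X$ of the $t_\tau$ pieces of that type.
This places these pieces in a table of $\lfloor\theta t_\tau\rfloor$ slots and gives functions $\rho_x^\tau$ for $x\in X$.
Pad each table to a multiple of $\Delta=\lceil\eps n/(sM)\rceil$ slots, and concatenate the tables in a fixed order of the types.
The padding adds at most $M(\Delta-1)\le\eps n/s$ slots, so the total is at most
\[
 T=\lfloor\theta(1+5\eps)n/s\rfloor.
\]

A \emph{profile} is a list of $M$ nonnegative multiples of $\Delta$ with sum at most $T$, and the profile of $G$ is the list of its table lengths.
Since $T/\Delta+1\le5\theta M/\eps$, there are at most $(5\theta M/\eps)^M$ profiles.
A profile assigns to each slot that it covers a type and a position within the table of that type.

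We now define $U'$, independently of $G$.
It contains $T$ disjoint copies of $U$, with vertices $(\sigma,u)$ for $0\le\sigma<T$ and $u\in V(U)$, and with no edges between different copies.
Its other vertices are all the possible \emph{skeleton labels}, each consisting of:
\begin{itemize}
\item an identifier, with advice naming fewer than $3w$ further identifiers as in Lemma~\ref{lem:id};
\item a profile;
\item for each type $\tau$, the $a$ bits of advice that determine a function $\rho^\tau$;
\item a subset of $[B']$.
\end{itemize}
There are at most $(n/s)2^E$ skeleton labels.
Two of them are adjacent if one names the identifier of the other.
A skeleton label is adjacent to $(\sigma,u)$ if its profile assigns to $\sigma$ a type $\tau=(f,\pi)$ and a position $\sigma'$ such that $\rho^\tau(\sigma')\in f(u)$.

Each profile also defines a pattern $f'\in\F'$.
On a skeleton label, $f'$ is the recorded subset of $[B']$.
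If the profile assigns the type $(f,\pi)$ to $\sigma$, then
\[
 f'(\sigma,u)=\pi(f(u))\setminus\{0\},
\]
and on the slots that the profile does not cover we take $f'=\emptyset$.
The bounds \eqref{eq:assembly} now hold.

It remains to embed $G[P]$.
Send $v\in Q$ to $(\sigma,\varphi_Q(v))$, where $\sigma$ is the slot of $Q$.
Send $x\in X$ to the label that records $\id(x)$, its earlier neighbors in $G[X]$, the profile of $G$, the functions $\rho_x^\tau$, and the set $\{j:xz_j\in E(G)\}$.
This map is injective.
It preserves adjacency and nonadjacency within $X$, within each piece, and between different pieces.

Now let $x\in X$ and $v\in Q$.
The number computed by the label of $x$ at the slot of $Q$ is the rank of $x$ in $\partial Q\cap X$.
If $x\notin\partial Q$, this rank is $0$ and the images are not adjacent.
Otherwise it is the index of $x$ in the ordered boundary $\partial Q$, which belongs to $f_Q(\varphi_Q(v))$ exactly when $xv\in E(G)$.
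So the map is an embedding.
By the definition of $\pi_Q$, the pattern of the profile of $G$ takes the value $\{j:vz_j\in E(G)\}$ at the image of each $v\in P$.
\end{proof}

\section{Universal graphs of linear order}
\subsection{The first scale}
We first apply Proposition~\ref{prop:assembly} once, using part (b) of Theorem~\ref{thm:slots}.
This step is what keeps the dependence on $k$ small.

\begin{proposition}\label{prop:base}
For $n\ge4$ we have $u_k(n)\le n(k\log\log n)^{O(k)}$.
\end{proposition}

\begin{proof}
Take $\eps=1/2$, so that $B=64(k+1)$.
Let $s=\lceil(\log n)^{k^c}\rceil$, where $c$ is a large absolute constant.
Then $s\ge B$ and $\log s=O(k^c\log\log n)$.
If $n<4Bs$, the claim follows from Corollary~\ref{cor:gl}.

Otherwise, Corollary~\ref{cor:gl} and Lemma~\ref{lem:tag} give an $(s,B)$-host with one pattern and $s(k\log s)^{O(k)}$ vertices.
Apply Proposition~\ref{prop:assembly} with $B'=0$ and the pair (b).
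Here $M=1$, $\theta=k^{O(k)}$ and $m\le n$, so $E\le k^{O(1)}\log\log n$, with an exponent independent of $c$.
For large $c$ we therefore have $2^E\le s$, and \eqref{eq:assembly} gives
\[
 u_k(n)\le n(k\log s)^{O(k)}+n\le n(k\log\log n)^{O(k)}.\qedhere
\]
\end{proof}

\subsection{The remaining scales}
We now iterate, using part (a).
Each step exponentiates the number of types, and a skeleton label must hold some advice for every type.
However, $E$ depends on $n$ only through $\log\log n$, so each step can also exponentiate the size of the pieces.
It is therefore enough for the size to start well ahead of the number of types.

\begin{theorem}[Upper bound]\label{thm:upper}
For all $k\ge2$ and $n\ge1$ we have $u_k(n)\le k^{O(k)}n$.
\end{theorem}

\begin{proof}
Let $\gamma$ and $c$ be positive integers, absolute constants to be chosen below.
For $i\ge0$ put
\[
 \eps_i=2^{-i-1},\qquad B_i=16(k+1)/\eps_i^2,\qquad A_0=k^{ck},\qquad A_{i+1}=2^{A_i^2},\qquad s_i=2^{A_i^\gamma}.
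\]
Note that $B_{i+1}=4B_i$ and $s_{i+1}\ge s_i^2$.
Since $\log\log s_0^2=O(k\log k)$, Proposition~\ref{prop:base} proves the theorem for $n\le s_0^2$.

We construct $(s_i,B_i)$-hosts $(U_i,\F_i)$ such that
\begin{equation}\label{eq:ind}
 M_i:=|\F_i|(4B_i+1)^{B_i}\le A_i
 \qquad\text{and}\qquad
 |U_i|\le\kappa_is_i,
\end{equation}
where $1\le\kappa_0\le k^{O(k)}$ and $\kappa_{i+1}=e^{7\eps_i}\kappa_i$.
For $i=0$ we use Lemma~\ref{lem:tag}.
Then $M_0=(4B_0+1)^{B_0}=k^{O(k)}$, which is at most $A_0$ when $c$ is large.

Suppose that \eqref{eq:ind} holds for $i$, and write $A=A_i$.
It implies that $2^{B_i}$, $4B_i$ and $1/\eps_i$ are all at most $A$.
Take any $n$ with $s_i^2\le n\le s_{i+1}^2$.
Then $n\ge4B_is_i$, so we may apply Proposition~\ref{prop:assembly} to $(U_i,\F_i)$ with $\eps=\eps_i$, $B'=B_{i+1}$ and the pair (a).

We have $\log\log m\le\log\log n\le1+\gamma A^2$ and $2^{O(w)}=A^{O(1)}$.
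Thus \eqref{eq:E} gives $E\le\gamma A^C$ for an absolute integer $C\ge1$ that does not depend on $\gamma$ or $c$.
We choose $\gamma=C+2$, and then take $c$ large enough that also $A_0\ge\max(64,\gamma+1)$.
It follows that $E+\log(1/\eps_i)\le A^\gamma=\log s_i$, that is, $2^E\le\eps_is_i$.
Therefore
\begin{equation}\label{eq:step}
 u_k(n)\le|U'|\le\bigl((1+\eps_i)(1+5\eps_i)\kappa_i+\eps_i\bigr)n\le\kappa_{i+1}n.
\end{equation}
Moreover,
\[
 |\F'|(4B_{i+1}+1)^{B_{i+1}}\le(10A^2)^A(4B_i+1)^{8B_i}\le(10A^2)^AA^8\le2^{A^2}.
\]
Taking $n=s_{i+1}$ establishes \eqref{eq:ind} for $i+1$.

The ranges $[s_i^2,s_{i+1}^2]$ cover every $n\ge s_0^2$.
Since $\sum_i\eps_i=1$, inequality \eqref{eq:step} gives $u_k(n)\le e^7\kappa_0n$ for all of them.
\end{proof}

\section{The dependence on $k$}
One might hope to replace $k^{O(k)}$ by $2^{O(k)}$, since there are only $2^{O(kn)}$ unlabeled partial $k$-trees on $n$ vertices.
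The obstacle is that the neighbors of a vertex may be drawn, a few at a time, from many different bags.
The labels in each bag are too short to record which subsets of it are used, so the universal graph must provide for most of them.

\subsection{A family of partial $k$-trees}
Let $k$ be large, let $n\ge2^{4k+1}$, and put
\[
 r=\lceil\log k\rceil,\qquad p=\Bigl\lfloor\frac{k}{\log k}\Bigr\rfloor,\qquad D=\Bigl\lfloor\frac{k-p}{r}\Bigr\rfloor,\qquad b=k^4,\qquad t=\Bigl\lfloor\frac{n}{2b^D}\Bigr\rfloor.
\]
Since $b^D\le2^{4k}$, we have $t\ge1$ and hence $t\ge n/(4b^D)$.

Take a forest with $t$ roots on level $1$, in which each node on levels $1,\dots,D$ has $b$ children and the nodes on level $D+1$ are leaves.
For each non-leaf node $\nu$, take a path $X_\nu$ on $p$ new vertices, and call one end its \emph{anchor}.
Join the anchor of $\nu$ to the anchor of its parent or, if $\nu$ is a root other than the first, to the anchor of the preceding root.
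Let $H_j$ be the graph induced by the paths on levels $1,\dots,j$.
It is a tree of maximum degree at most $b+3$, and $t\le|H_j|\le2ptb^{j-1}$.

For each non-root node $\nu$, choose a set $F_\nu$ of $r$ vertices on the path of its parent.
Let $S_\nu$ be the union of these sets over $\nu$ and its non-root ancestors; for a root, $S_\nu=\emptyset$.
Form a graph $G$ from $H_D$ by adding, for each leaf $\nu$, a vertex whose neighborhood is $S_\nu$.

\begin{lemma}\label{lem:family}
For every choice of the sets $F_\nu$, the graph $G$ is a partial $k$-tree with at most $n$ vertices.
\end{lemma}

\begin{proof}
There are at most $tb^D+2ptb^{D-1}\le n$ vertices.
Join consecutive roots to make the forest into a tree.
The bag of a non-leaf node $\nu$ consists of $X_\nu\cup S_\nu$ and the anchor of its parent or of the preceding root, if there is one.
The bag of a leaf $\nu$ consists of $S_\nu$ and the vertex added for $\nu$.
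This is a tree decomposition of $G$, and its bags have at most $p+Dr+1\le k+1$ vertices.
\end{proof}

\subsection{Counting vertices with a given neighborhood}
We now choose the sets $F_\nu$ against a given universal graph, one level at a time.

\begin{theorem}[Lower bound]\label{thm:lower}
For all sufficiently large $k$ and all $n\ge2^{4k+1}$,
\[
 \log u_k(n)\ge\log n+k\log k-O(k\log\log k).
\]
\end{theorem}

\begin{proof}
Let $U$ be a universal graph with $N=u_k(n)$ vertices.
We may assume that $N\le k^kn$, so that $N/t\le k^{O(k)}$.

We first bound the number of embeddings of $H_j$ in $U$.
Write $h=|H_j|$.
There are at most $(eN/h)^h$ possible images.
Each image induces a copy of a tree of maximum degree at most $b+3$, so it arises from at most $h(b+3)^{h-1}$ embeddings.
The number of embeddings is therefore at most
\begin{equation}\label{eq:emb}
 \exp\bigl(O(hk\log k)\bigr)\le\exp\bigl(O(k^2tb^{j-1})\bigr).
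\end{equation}

Put $q=\binom pr$, $\delta=1/(4D)$ and $\lambda_j=(N/t)(\delta q)^{-j}$.
Let $1\le j\le D$, and let $\varphi$ be an embedding of $H_j$.
The \emph{volume} of a node $\nu$ on level $j+1$ is the number of vertices of $U$ whose set of neighbors in $\varphi(H_j)$ is exactly $\varphi(S_\nu)$.
Call $\nu$ \emph{light} if its volume is at most $\lambda_j$, and \emph{heavy} otherwise.
Nodes on earlier levels are classified by the corresponding restrictions of $\varphi$, and all roots are declared light.

We claim that the sets $F_\nu$ can be chosen so that, for every $j$ and every embedding of $H_j$, at most $2\delta tb^j$ of the $tb^j$ nodes on level $j+1$ are heavy with a light parent.
Suppose that the choices have been made through level $j$.
Make those on level $j+1$ independently and uniformly, and fix an embedding $\varphi$ of $H_j$.

If $j\ge2$, consider a light node $\nu$ on level $j$.
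The $q$ possible choices for one of its children define disjoint subsets of the set counted by the volume of $\nu$.
At most $\lambda_{j-1}/\lambda_j=\delta q$ of these choices make the child heavy.
If $j=1$, the $tq$ pairs consisting of a root and a choice define disjoint subsets of $V(U)$, so at most $N/\lambda_1=\delta tq$ of them give a heavy child.

In both cases, the number of heavy nodes on level $j+1$ with a light parent is a sum of independent indicator variables with mean at most $\delta tb^j$.
By the Chernoff bound, it exceeds $2\delta tb^j$ with probability at most
\[
 \exp(-\delta tb^j/3)\le\exp(-k^3tb^{j-1}/12).
\]
For large $k$, the product of this probability with \eqref{eq:emb} is less than $1$.
Some choice on level $j+1$ therefore works for every $\varphi$, which proves the claim.

By Lemma~\ref{lem:family}, the resulting graph $G$ embeds in $U$; restrict this embedding to each $H_j$.
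Every heavy leaf is, or descends from, a heavy node with a light parent.
Hence the proportion of heavy leaves is at most $2\delta D=1/2$, and some leaf is light.
Its volume is at least $1$, because it counts the image of the vertex added for that leaf.
Thus $\lambda_D\ge1$, and
\[
 \frac Nn\ge\frac tn(\delta q)^D\ge\frac14\Bigl(\frac{\delta q}{b}\Bigr)^D.
\]
Finally, $q\ge(p/r)^r$ gives $\log(\delta q/b)\ge r\bigl(\log k-O(\log\log k)\bigr)$, while $Dr=k-O(k/\log k)$.
The theorem follows.
\end{proof}

Theorems~\ref{thm:upper} and~\ref{thm:lower} together prove \eqref{eq:main}.
They leave the coefficient of $k\log k$ undetermined.

\section{Special cases}
\subsection{Forests ($k=1$)}
Forests are partial $2$-trees, so Theorem~\ref{thm:upper} contains the bound $u_1(n)=O(n)$ of \cite{adk}.
It does not recover the efficient encoding and decoding given there.

\subsection{Series-parallel graphs ($k=2$) and beyond}
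For $k=2$ we obtain induced-universal graphs with $O(n)$ vertices for series-parallel graphs, and in particular for outerplanar graphs.
More generally, the graphs that exclude a fixed planar graph as a minor have bounded treewidth \cite{rs}.
Every such class therefore has adjacency labels of $\log n+O(1)$ bits, which is optimal up to the additive constant.

\end{document}
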